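\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\sW}{\mathsf W}
\newcommand{\sw}{\mathsf w}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\underline{\textsc{Step #1}}: #2.}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{Spt}

\title{The Dimension of the Dissipation Measure in Euler Flows}
\author{Claude}
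\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For weak solutions of the incompressible Euler equations in $L^p_tB^\sigma_{p,\infty}$, we bound from below the Hausdorff dimension of any set charged by the Duchon--Robert measure. The bound depends on the exponents only through $\frac{p\sigma-1}{p-3}$, and it improves that of De Rosa, Drivas, Inversi and Isett for every finite $p>3$. We prove that it is optimal for all exponents in dimension $d\geq 11$, and for $\sigma<\max\{\frac1p,\frac17\}$ in every dimension $d\geq3$. The examples satisfy the local energy inequality. For $d\ge 11$ they include flows of any H\"older exponent below $\frac13$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 2$ and let $u\in L^3_{x,t}$ be a weak solution of
\begin{equation}\label{E}\tag{E}
\partial_tu+\div(u\otimes u)+\nabla q=0,\qquad \div u=0\qquad\text{in }\T^d\times(0,T),
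\end{equation}
where $\T=\R/\Z$. Its Duchon--Robert distribution \cite{DR} is
$$
D:=-\partial_t\frac{|u|^2}{2}-\div\Big(\Big(\frac{|u|^2}{2}+q\Big)u\Big).
$$
For strong inviscid limits of suitable Navier--Stokes solutions, $D$ is a non-negative measure. We ask how small a set it can charge, given the regularity of $u$.

Throughout, $p\in(3,\infty]$ and $\sigma\in(0,\frac13)$. We set
$$
h:=\frac{p\sigma-1}{p-3}\qquad(h:=\sigma\ \text{ if }p=\infty).
$$
De Rosa, Drivas, Inversi and Isett \cite[Theorem 1.1]{DDII} proved that if $u\in L^p_tB^\sigma_{p,\infty}$ and $D$ is a measure, then
\begin{equation}\label{old}
|D|\ll\mathcal H^\gamma\qquad\text{for }\ \gamma<d+1-\frac{1-3h}{1-\sigma}.
\end{equation}
This followed \cite{DI,DDI} and is, to our knowledge, the best available bound; see also the survey \cite{Dr}. We replace the threshold in \eqref{old} by the continuous non-decreasing function
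$$
\gamma_d(h):=\begin{cases}
d+\frac{2h}{1-h}&\text{if } 0\le h\le\frac13,\\
d+3h&\text{if } -\frac{d-1}{3}\le h\le0,\\
\frac{d+2h}{1-h}&\text{if } -\frac d2\le h\le-\frac{d-1}3,\\
0&\text{if } h\le-\frac d2 .
\end{cases}
$$

\begin{theorem}[Dimension of the dissipation]\label{T:main}
Let $u\in L^p_tB^\sigma_{p,\infty}$ be a weak solution of \eqref{E} such that $D$ is a real-valued Radon measure. For every $0\le\gamma<\gamma_d(h)$,
\begin{itemize}
\item[(i)] $|D|\ll\mathcal H^\gamma$;
\item[(ii)] $|D|(B_r(x,t))=O(r^\gamma)$ as $r\to0$, for $|D|$-a.e.\ $(x,t)$.
\end{itemize}
\end{theorem}

One has $\gamma_d(h)\ge d+1-\frac{1-3h}{1-h_+}$, and $h_+<\sigma$ when $p<\infty$. Hence the new threshold is strictly larger than the one in \eqref{old} for every finite $p$. For $d=3$, $p=4$ and $\sigma=\frac14$, for instance, it is $3$ in place of $\frac83$. The two agree at $p=\infty$. Our second result shows that each branch of $\gamma_d$ is needed.

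\begin{theorem}[Sharpness]\label{T:sharp}
Assume one of the following:
$$
\text{\rm(a)}\ \ d\ge3\text{ and }\sigma<\tfrac1p;\qquad\quad
\text{\rm(b)}\ \ d\ge3\text{ and }\sigma<\tfrac17;\qquad\quad
\text{\rm(c)}\ \ d\ge11 .
$$
For every $\gamma>\gamma_d(h)$ there is a weak solution $u\in L^p_tB^\sigma_{p,\infty}$ on $\T^d\times(0,1)$ such that $D$ is a non-zero, non-negative measure and $\dim_{\mathcal H}\spt D<\gamma$.
\end{theorem}

The construction of lower-dimensional dissipation measures, and the sharpness of \eqref{old}, were left open in \cite[Section 5.3]{DDII}. Theorems \ref{T:main} and \ref{T:sharp} determine the critical dimension for all $p$ and $\sigma$ when $d\geq11$. We do not prove sharpness when $d=2$, or when $3\le d\le10$ and $\sigma\ge\max\{\frac1p,\frac17\}$; see Section \ref{S:open}.

In terms of the structure function exponents $\zeta_p=p\sigma$, the constraint is affine in $p$.

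\begin{corollary}[Intermittency]\label{C:int}
Let $u\in L^p_tB^{\zeta_p/p}_{p,\infty}$ solve \eqref{E}, with $3<p<\infty$ and $0<\zeta_p<p$. Suppose that $D$ is a measure and that $|D|$ charges a Borel set of Hausdorff dimension $d+1-\kappa$, with $\kappa>0$. Then
\begin{equation}\label{zeta}
\frac{\zeta_p-1}{p-3}\le\begin{cases}\frac{1-\kappa}{3-\kappa}&\text{if }\kappa\le1,\\[2pt] \frac{1-\kappa}{3}&\text{if }1\le\kappa\le d,\\[2pt] \frac{1-\kappa}{d+3-\kappa}&\text{if }\kappa\ge d.\end{cases}
\end{equation}
\end{corollary}

The theorems rest on three propositions. An eddy of size $\ell$ and velocity $\ell^a$ lives for a time $\ell^{1-a}$ and transfers energy at the rate $\ell^{3a-1}$. Accordingly, for $a<\frac13$ and $\ell<1$ we put
$$
\tau:=\ell^{1-a},\qquad\rho:=\max\{\ell,\tau\},\qquad Q^a_\ell(x,t):=\{(y,s):|y-x|_\infty\le\rho,\ |s-t|\le\tau\}.
$$

\begin{proposition}[Density on eddies]\label{P:density}
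Under the assumptions of Theorem \ref{T:main}, for every $a<h$,
\begin{equation}\label{Pa}\tag{$\mathrm P_a$}
|D|(Q^a_\ell(z))=O\big(\ell^{3a-1}|Q^a_\ell|\big)\quad\text{as }\ell\to0,\qquad\text{for $|D|$-a.e. }z.
\end{equation}
\end{proposition}

The proof is a bootstrap in $a$. A density bound forces $u$ to be regular at typical points of $|D|$, and this regularity improves the density bound.

The other two propositions produce solutions. A \emph{step function} on $\R^{d+1}$ is a compactly supported function that is constant on each component of the complement of finitely many hyperplanes.

\begin{proposition}[Prescribed energy transport]\label{P:block}
Let $d\ge3$ and let $(e,F):\R^{d+1}\to[0,\infty)\times\R^d$ be a step function with $F=0$ on $\{e=0\}$. For every large $\Gamma$ there is a weak Euler solution $(u,q)$ on $\R^{d+1}$, vanishing on $\{e=0\}$, with
$$
D=-\Gamma(\partial_te+\div F).
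$$
For all $r\in[1,\infty)$ and $s\in(0,1)$ it satisfies $u,q\in L^r_{x,t}$ and $\|u(\cdot+y)-u\|^r_{L^r_{x,t}}\lesssim|y|^s$.
\end{proposition}

\begin{proposition}[Prescribed amplitudes]\label{P:holder}
Let $d\ge3$ and $0<\beta<\frac17$, or let $d\ge11$ and $0<\beta<\frac13$. There are $N,C>0$ and arbitrarily large integers $\lambda$ with the following property. Let $b_n$, $n\ge1$, be smooth positive functions on $[0,1]$ with $\sum_n\sup b_n<\infty$ and
\begin{equation}\label{amp}
\lambda^{-\beta}\le\frac{b_{n+1}}{b_n}\le1,\qquad\Big|\Big(\frac{\partial_t}{\lambda^nb_n}\Big)^k\log b_i\Big|\le k!^2\quad\text{for }k\ge1,\ i\in\{n,n+1\}.
\end{equation}
Then there is a continuous weak solution $u=\sum_nW_n$ on $\T^d\times(0,1)$ with
$$
|W_n|+\lambda^{-n-1}|\nabla W_n|\le Cb_n(t),\qquad D=-N\frac{d}{dt}\sum_nb_n^2 .
$$
\end{proposition}

Section \ref{S:tools} collects the tools and Section \ref{S:proofs} contains the proofs. Section \ref{S:cor} gives two further consequences. Section \ref{S:disc} discusses related work, the origin of the methods and the remaining cases.

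\section{Tools}\label{S:tools}

\subsection{Local energy estimates}
Let $p<\infty$ and let $u\in L^p_tB^\sigma_{p,\infty}$ solve \eqref{E}. Write $u_\ell$ for the spatial mollification with a kernel supported in $B_\ell$, and set $u'=u-u_\ell$ and $R^\ell=u_\ell\otimes u_\ell-(u\otimes u)_\ell$. We use two known facts. First, the zero-mean pressure belongs to $L^{p/2}_tB^{2\sigma}_{p/2,\infty}$ \cite{CDF}. Second, by \cite[Proposition 1.3]{DDII},
\begin{equation}\label{identity}
-D=(\partial_t+u_\ell\cdot\nabla)\frac{|u'|^2}2+\div\Big(\Big(\frac{|u'|^2}2+q-q_\ell\Big)u'\Big)+u'\cdot\div R^\ell+u'\otimes u':\nabla u_\ell .
\end{equation}
Define
$$
G_\ell(x,t):=\Big(\fint_{B_\ell}|u(x+y,t)-u(x,t)|^p+|q(x+y,t)-q(x,t)|^{p/2}\,dy\Big)^{1/p}.
$$
Then $\|G_\ell\|_{L^p_{x,t}}\lesssim\ell^\sigma$, and $G_\ell\lesssim G_{\ell'}$ for $\ell\le\ell'\le2\ell$. Subtracting the constants $u(x,t)$ and $q(x,t)$ inside the convolutions gives the pointwise bounds
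\begin{equation}\label{pointwise}
|u'|+\ell|\nabla u_\ell|\lesssim G_\ell,\qquad|q-q_\ell|+\ell|\nabla q_\ell|+\ell|\nabla R^\ell|\lesssim G_\ell^2 .
\end{equation}
If $D$ is a measure, \eqref{identity} therefore gives, for every compactly supported Lipschitz $\chi$,
\begin{equation}\label{local}
|\av{D,\chi}|\lesssim\int G_\ell^2|\partial_t\chi|+(|u|+G_\ell)G_\ell^2|\nabla\chi|+\ell^{-1}G_\ell^3|\chi| .
\end{equation}

\subsection{Differentiation of measures}\label{S:diff}
Fix $a$. Up to translation, the boxes $Q^a_\ell$ are ordered by inclusion. If no box of a family contains the centre of another, then at most $2^{d+1}$ of them contain a given point, one for each orthant. As in Besicovitch's theorem, the centred maximal operator of any Radon measure $\mu\geq0$ is then of weak type $(1,1)$. Hence $\fint_{Q^a_\ell(z)}f\,d\mu\to f(z)$ for $\mu$-a.e.\ $z$, whenever $f\in L^1_{\rm loc}(\mu)$; see \cite{Gu}.

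\subsection{Mikado flows}
We write $\av{\cdot}$ for the mean on $\T^m$ and set $\Lambda:=\{e_i\}\cup\{e_i\pm e_j:i<j\}\subset\Z^m$. The matrices $\zeta\otimes\zeta$, $\zeta\in\Lambda$, span the symmetric matrices, and their sum is $(2m-1)I$. The next lemma is a variant of constructions in \cite{DS,DK}.

\begin{lemma}\label{L:mikado}
For each $\zeta\in\Lambda$ let $\psi_{\zeta,1},\dots,\psi_{\zeta,4}$ be translates of a bounded non-zero function $\psi_\zeta\ge0$ on $\T^m$. Assume that all the $\psi_{\zeta,k}$ have disjoint supports. There are real analytic functions $c_{\zeta,k}$ of $(A,v,R,\phi)$, defined near $(I,0,I,0)$ with $R$ symmetric, such that $w=\sum c_{\zeta,k}\psi_{\zeta,k}A^{-1}\zeta$ satisfies
$$
\av w=v,\qquad\av{w\otimes w}=R,\qquad\av{|w|^2w}=\phi .
$$
\end{lemma}

\begin{proof}
Put $s_{\zeta,i}=\av{\psi_\zeta^i}\sum_kc_{\zeta,k}^i$. For $A=I$ the three moments are $\sum s_{\zeta,1}\zeta$, $\sum s_{\zeta,2}\zeta\otimes\zeta$ and $\sum s_{\zeta,3}|\zeta|^2\zeta$. This is a surjective linear function of $s$. It equals $(0,I,0)$ when each $(c_{\zeta,k})_k$ is a suitable multiple of $(-2,-1,1,2)$. At that point $c\mapsto s$ is a submersion, by the Vandermonde determinant. Apply the implicit function theorem.
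\end{proof}

\subsection{Gevrey bounds}
Let $\mathcal X$ be a finite family of vector fields. We call $f$ \emph{$\mathcal X$-bounded} if
$$
|X_1\cdots X_kf|\le C^{k+1}k!^2\qquad\text{for all }k\ge0\text{ and }X_1,\dots,X_k\in\mathcal X .
$$
When $\mathcal X$ consists of the coordinate fields we call $f$ \emph{Gevrey}. Gevrey cutoffs and partitions of unity exist. By the Leibniz rule, $\mathcal X$-bounded functions are closed under sums, products and the action of $\mathcal X$. Here and in the next lemma, the new constants depend only on the old ones and on the number of fields.

\begin{lemma}\label{L:gevrey}
\begin{itemize}
\item[(i)] If the fields of $\mathcal X'$ are combinations of those of $\mathcal X$ with $\mathcal X$-bounded coefficients, then $\mathcal X$-bounded functions are $\mathcal X'$-bounded.
\item[(ii)] If $F(\cdot,y)$ is $\mathcal X\cup\{\partial_y\}$-bounded and $Xg$ is $\mathcal X$-bounded for all $X\in\mathcal X$, then $F(\cdot,g)$ is $\mathcal X$-bounded.
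\end{itemize}
\end{lemma}

\begin{proof}
In $X_1'\cdots X'_kf$ select one term from each $X_i'$, which can be done in $|\mathcal X|^k$ ways, and expand. Suppose that $f$ and the $k$ coefficients receive $d_0,\dots,d_k$ derivatives. The resulting term is at most $C^{2k+1}\prod d_i!^2$, and there are at most $k!/\prod d_i!$ such terms. There are at most $4^k$ vectors $(d_i)$, and $\prod d_i!\le k!$. This proves (i). For (ii), apply (i) to the fields $X+(Xg)\cdot\partial_y$.
\end{proof}

Given a smooth vector field $v$ on $\T^m\times[0,1]$, a number $L>0$ and a function $b(t)>0$, set
\begin{equation}\label{fields}
D_t:=\partial_t+v\cdot\nabla,\qquad Z_0:=\frac LbD_t,\qquad Z_j:=L\partial_j,\qquad s(t):=\frac1L\int_0^tb .
\end{equation}
Let $\|f\|$ be the supremum of $|Z_{i_1}\cdots Z_{i_k}f|/k!^2$ over all points, all components and all words of length $k\ge0$.

\begin{lemma}\label{L:transport}
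Suppose that $\|\frac Lb\nabla v\|\le\eta\le1$, that $D_t\Phi=0$ and that $\Phi(x,t_0)=x/L$. On $\{|s-s(t_0)|\le1\}$ the matrix $L\nabla\Phi$ is $\{Z_0,\dots,Z_m\}$-bounded, and $|L\nabla\Phi-I|\le C\eta$. The constants depend only on $m$.
\end{lemma}

\begin{proof}
For a word $\omega$ of length $k\geq 1$ in the spatial fields, the Leibniz rule gives
\begin{equation}\label{comm}
Z_0Z_\omega\Phi=-\sum_{\emptyset\ne\omega'\subset\omega}\sum_lZ_{\omega'}(v_l/b)\,Z_lZ_{\omega\setminus\omega'}\Phi .
\end{equation}
The first factor is at most $\eta(|\omega'|-1)!^2$. Moreover
\begin{equation}\label{binom}
\sum_{i=1}^k\binom ki(i-1)!^2(k-i+1)!^2\le k\,k!^2\sum_{i=1}^k\binom k{i-1}^{-1}\le3k\,k!^2 .
\end{equation}
Gr\"onwall's inequality and induction on $k$ give $|Z_\omega\Phi|\le e^{3mk|s-s(t_0)|}k!^2$. The case $k=1$ also gives the bound on $L\nabla\Phi-I$.

Any other word of length $k$ has the form $Z_{\tilde\omega}Z_0Z_\omega$ with $\omega$ spatial, and it annihilates $\Phi$ if $\omega$ is empty. Otherwise, apply $Z_{\tilde\omega}$ to \eqref{comm}. If words of length $1\le i<k$ obey the bound $C^ii!^2$, then \eqref{binom} bounds the result by $3m(k-1)(k-1)!^2C^{k-1}$. The induction closes with $C=e^{3m}$.
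\end{proof}

\section{Proof of the main results}\label{S:proofs}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{P:density}]
The case $p=\infty$ follows from the finite case, since $h\to\sigma$ as $p\to\infty$. So let $p<\infty$ and put $\theta=1-\frac3p$. We have $\ell^{3a-1}|Q^a_\ell|\simeq\tau^{\mathsf d(a)}$, where
$$
\mathsf d(a)=\frac{d+2a}{1-a}\quad(a\le0),\qquad\qquad\mathsf d(a)=d+\frac{2a}{1-a}\quad(a\ge0).
$$
In particular \eqref{Pa} is trivial for $a\le-\frac d2$. Assume \eqref{Pa} for some $a\in[-\frac d2,h)$, and write $Q_\ell=Q_\ell^a$. Implicit constants may depend on the point $z$.

\step1{Increments at typical points}

We claim that for every $b<a+\theta(h-a)$ and $|D|$-a.e.\ $z$,
\begin{equation}\label{incr}
\Big(\fint_{Q_\ell(z)}G_\ell^p\Big)^{1/p}=O(\ell^b).
\end{equation}
Let $E_M$ be the set of $z\in\T^d\times[\frac1M,T-\frac1M]$ such that $|D|(Q_\ell(z))\le M\ell^{3a-1}|Q_\ell|$ for all $\ell<M^{-2}$. These sets exhaust $|D|$. A box $Q_\ell(z')$ that contains a point $z\in E_M$ lies in $Q_{4\ell}(z)$. Hence
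\begin{equation}\label{unif}
|D|(E_M\cap Q_\ell(z'))\lesssim_M\ell^{3a-1}|Q_\ell|\qquad\text{for all }z'\text{ and all small }\ell .
\end{equation}
By Fubini's theorem,
$$
\int_{E_M}\fint_{Q_\ell(z)}G_\ell^p\;d|D|(z)\lesssim_M\ell^{3a-1+p\sigma}=\ell^{p(a+\theta(h-a))}.
$$
Multiply by $\ell^{-pb}$ and sum over dyadic $\ell$. The sum converges, which proves \eqref{incr}.

\step2{Size of the velocity at typical points}

We claim that for $|D|$-a.e.\ $z$,
\begin{equation}\label{vel}
\Big(\fint_{Q_\ell(z)}|u|^p\Big)^{1/p}=O(\rho/\tau).
\end{equation}
If $a>0$, then $Q^a_\ell=Q^0_\tau$ and \eqref{Pa} implies $(\mathrm P_0)$. So it suffices to treat $a\le0$, where $\rho/\tau=\ell^a$.

Fix $b>a$ with $b\ne0$, and $z=(x_0,t_0)$, for which \eqref{incr} holds. Write $Q_\ell(z)=K_\ell\times I_\ell$ and
$$
m_\ell(t)=\fint_{K_\ell}u_\ell\,dx,\qquad g_\ell(t)=\Big(\fint_{K_\ell}G_\ell^p\,dx\Big)^{1/p},\qquad V_\ell=\sup_{I_\ell}|m_\ell| .
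$$
By \eqref{pointwise} and Poincar\'e's inequality,
\begin{equation}\label{poinc}
\fint_{K_\ell}|u_\ell-m_\ell|^p+|u-m_\ell|^p\,dx\lesssim g_\ell^p,\qquad\text{and hence}\qquad|m_\ell-m_{2\ell}|\lesssim g_{2\ell}.
\end{equation}
The equation $\partial_tu_\ell=-u_\ell\cdot\nabla u_\ell-\nabla q_\ell+\div R^\ell$ shows that $m_\ell$ is absolutely continuous, with $|m_\ell'|\lesssim\ell^{-1}(|m_\ell|g_\ell+g_\ell^2)$. Its oscillation on $I_\ell$ is therefore $O(\ell^{b-a}V_\ell+\ell^{2b-a})$. By \eqref{incr} and \eqref{poinc}, $|m_\ell-m_{2\ell}|\lesssim\ell^b$ at some time in $I_\ell$. Thus
$$
V_\ell\le V_{2\ell}+C\ell^b+C\ell^{b-a}V_\ell .
$$
Since $\ell^{b-a}$ is summable over dyadic scales, iteration gives $V_\ell\lesssim1+\ell^b\lesssim\ell^a$. Together with \eqref{incr} and \eqref{poinc}, this proves \eqref{vel}.

\step3{Improvement of the density}

Write $D=f|D|$ with $|f|=1$. By Section \ref{S:diff}, for $|D|$-a.e.\ $z$ we have $f(z)D(Q_r(z))\ge\frac12|D|(Q_r(z))$ for all small $r$. The function $\chi=\frac2\ell\int_{\ell/2}^\ell\mathbf 1_{Q_r(z)}\,dr$ is supported in $Q_\ell(z)$ and satisfies $|\partial_t\chi|\lesssim\tau^{-1}$ and $|\nabla\chi|\lesssim\rho^{-1}$. Take $b=a+\frac\theta2(h-a)$. By \eqref{local}, \eqref{incr}, \eqref{vel} and H\"older's inequality,
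$$
|D|(Q_{\ell/2}(z))\le2|\av{D,\chi}|\lesssim|Q_\ell|\big(\ell^{2b}\tau^{-1}+\ell^{3b-1}\big)\lesssim\tau^{\mathsf d(a)+\frac{\theta(h-a)}{1-a}} .
$$
If $a'\ge a$, a box $Q^{a'}$ is contained in the box $Q^a$ with the same centre and the same $\tau$. Since $\mathsf d$ is Lipschitz on $[-\frac d2,\frac13]$, we obtain $(\mathrm P_{a'})$ for all $a\le a'\le a+c(h-a)$, where $c=c(d,p)\in(0,1)$. Starting from $a=-\frac d2$, finitely many repetitions reach any exponent below $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Choose $a\in(-\frac d2,h)$ with $\gamma_d(a)\ge\gamma$, and let $\mu=|D|\llcorner E_M$. A ball of radius $r$ lies in a box with $\tau=r$, so \eqref{unif} gives $\mu(B_r)\lesssim r^{\mathsf d(a)}$. If $a<0$, the ball is also covered by $O(r^a)$ boxes with $\ell=r$, so $\mu(B_r)\lesssim r^{d+3a}$. In all cases $\mu(B_r)\lesssim r^{\gamma_d(a)}$ for every small ball. This gives $\mu\ll\mathcal H^\gamma$, and hence (i). It also gives (ii) at every $|D|$-density point of $E_M$.
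\end{proof}

\begin{proof}[Proof of Corollary \ref{C:int}]
For every $\sigma<\frac13$ with $\sigma\le\zeta_p/p$, Theorem \ref{T:main} gives $\gamma_d(h)\le d+1-\kappa$. Since $\gamma_d(\frac13)=d+1$, this forces $\zeta_p<\frac p3$, and we may take $\sigma=\zeta_p/p$. Inverting $\gamma_d$ on $[-\frac d2,\frac13]$ gives \eqref{zeta}.
\end{proof}

\subsection{Piecewise constant solutions}

In this subsection $d\ge3$. A \emph{state} is $z=(v,M,e,F)$, with $v,F\in\R^d$, $e\in\R$ and $M$ a symmetric matrix. We put
$$
\mathcal Lz:=(\div v,\ \partial_tv+\div M,\ \partial_te+\div F),\qquad\omega(z):=\frac{|v|}{e^{1/2}}+\frac{|M|}e+\frac{|F|}{e^{3/2}}\quad(e>0).
$$
A state is \emph{exact} if it has the form $\mathcal Z(u,q):=\big(u,\,u\otimes u+qI,\,\frac12|u|^2,\,(\frac12|u|^2+q)u\big)$.

\begin{lemma}\label{L:pattern}
There are $\omega_0\in(0,1)$, a ball in $\R^{d+1}$ and a finite family of hyperplanes with the following property. Let $A\ge1$ and let $z$ be a state with $0<e\le A^2$ and $\omega(z)\le\omega_0$. Then there is a step function $Z$, supported in the ball and jumping only across those hyperplanes, such that $\mathcal LZ=0$ and
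$$
z+\sum_{k\in\Z^{d+1}}Z(\cdot-k)\quad\text{is exact almost everywhere.}
$$
The four components of $Z$ are bounded by $CA$, $CA^2$, $CA^2$ and $CA^3$.
\end{lemma}

\begin{proof}
For $\zeta\in\Lambda$ choose $A_\zeta\in GL_d(\Z)$ with $A_\zeta e_1=\zeta$. Take four translates in $\T^d$ of each tube $A_\zeta(\R\times[0,\frac1{m_0}]^{d-1})$. Since $d\ge3$, all these tubes are disjoint for generic translations and a large integer $m_0$.

Put $q=(\tr M-2e)/d$. We apply Lemma \ref{L:mikado} to the indicators of the tubes and rescale by $(2e/d)^{1/2}$. If $\omega_0$ is small, this gives $u=\sum_{\mathcal T}c_{\mathcal T}\mathbf 1_{\mathcal T}\zeta_{\mathcal T}$ with $|c_{\mathcal T}|\le CA$ and
$$
\av u=v,\qquad\av{u\otimes u}=M-qI,\qquad\tfrac12\av{|u|^2u}=F-qv .
$$
Then $\av{\mathcal Z(u,q)}=z$. So $\mathcal Z(u,q)-z$ is a finite sum of fields
\begin{equation}\label{tube}
f\cdot(c_1\zeta,\ c_2\zeta\otimes\zeta,\ c_3,\ c_4\zeta),\qquad f=\mathbf 1_{\mathcal T}-|\mathcal T|,
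\end{equation}
with $|c_1|\le CA$, $|c_2|+|c_3|\le CA^2$ and $|c_4|\le CA^3$. It remains to write \eqref{tube} as the periodization of a step function in the kernel of $\mathcal L$.

That kernel is preserved by translations, by dilations, and by the changes $x\mapsto Px$, $z\mapsto(Pv,PMP^T,e,PF)$. We may thus assume that $\zeta=e_1$, that the period is $m_0$, and that $f(x_2,\dots,x_d)$ is constant on unit cubes. Having mean zero, $f$ is a discrete Laplacian. So we may assume that $f$ is the periodization of the second difference, in a direction $e_j$ with $j\geq2$, of the indicator of a unit cube.

Let $B(t,x_1,x_j)$ be the convolution of the uniform probability measures on the five segments from the origin to
$$
(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,1,1),\quad(2,4,1).
$$
This is a box spline \cite{BHR}. Any three of the five vectors are independent. For two distinct ones $\xi,\xi'$, the derivative $\partial_\xi\partial_{\xi'}B$ is therefore a combination of indicators of parallelepipeds. These derivatives span all second derivatives, because a symmetric form for which the five vectors are pairwise orthogonal must vanish. Hence $\nabla^2B$ is a step function. Also, the sum of the integer translates of $B$ in $(t,x_1)$ is $\mathbf 1_{[0,1]}^{*3}(x_j)$, whose second derivative is the second difference of $\mathbf 1_{[0,1]}$.

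Let $\phi=B\prod_{i\ne1,j}\mathbf 1_{[0,1]}(x_i)$ and $\Sigma=e_1\otimes e_j+e_j\otimes e_1$. With subscripts on $\phi$ denoting derivatives, set
\begin{align*}
v&=c_1(\phi_{jj}e_1-\phi_{1j}e_j),\qquad e=c_3\phi_{jj},\qquad F=-c_3\phi_{tj}e_j+c_4(\phi_{jj}e_1-\phi_{1j}e_j),\\
M&=c_1(2\phi_{t1}e_j\otimes e_j-\phi_{tj}\Sigma)+c_2(\phi_{jj}e_1\otimes e_1-\phi_{1j}\Sigma+\phi_{11}e_j\otimes e_j).
\end{align*}
This step function is annihilated by $\mathcal L$. The sum of its translates by $\{0,\dots,m_0-1\}^2$ in $(t,x_1)$ has periodization \eqref{tube}.
\end{proof}

We use the coordinates $y_0=x_1+t$, $y_1=x_1$ and $y_j=x_1+x_j$ for $j\ge2$. All of them satisfy $\partial_{x_1}y_j=1$. A \emph{cell} is an open cube in these coordinates. A state is \emph{hot} if $e\ge2$ and $\omega(z)\le\omega_0/2$.

\begin{lemma}\label{L:cell}
Let $z$ and $A$ be as in Lemma \ref{L:pattern}. Let $\epsilon\in(0,1)$, let $\eta^{-1}$ be a positive integer, and let $Q$ be a cell of side $\ell$. There are a step function $z'$ on $Q$ with $\mathcal L((z'-z)\mathbf 1_Q)=0$, and disjoint cells $Q_i\subset Q$ of sides $\ell_i$, such that:
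\begin{itemize}
\item[(i)] $z'$ is exact a.e.\ outside $\bigcup Q_i$. On $Q_i$ it is a constant $z_i$ with $e_i\le C_0^2A^2$, and either $z_i$ is hot or $|z_i-z|\le\epsilon$.
\item[(ii)] $\sum\ell_i^{d+1-s}\le C_sA^2\epsilon^{-1}\eta^{1-s}\ell^{d+1-s}$ for all $s\in[0,1)$.
\item[(iii)] $|z'|\le CA^3$, and $(v'-v)\mathbf 1_Q$ has total variation at most $CA\eta^{-1}\ell^d$.
\end{itemize}
The constants $C$ and $C_0\geq1$ depend only on $d$.
\end{lemma}

\begin{proof}
By scaling we take $Q=\{y\in(0,1)^{d+1}\}$. Put $\alpha=\min_jy_j$, $\alpha'=\min_j(1-y_j)$ and $\delta=\min\{\alpha,\alpha'\}$. Let $K$ be a large number, chosen below.

Let $\tilde Z$ be the sum of those $Z(\cdot/\eta-k)$ whose supporting ball lies in $\{\delta>K\eta\}$. Then $\mathcal L\tilde Z=0$, and $z+\tilde Z$ is exact on $\{\delta>(K+L)\eta\}$ for some $L=L(d)$.

The cutoff layer has to be supplied with energy, which we borrow from the collar $\{0<\delta<K\eta\}$. Let $f$ be continuous and zero outside $[0,(K+L)\eta]$, with slope $-L/K$ on $(0,K\eta)$ and slope $1$ on $(K\eta,(K+L)\eta)$. Let $\psi$ be $f(\alpha)-f(\alpha')$ truncated to the interval $[-\frac LK\delta_+,\frac LK\delta_+]$. Then $\psi$ is piecewise affine with boundedly many pieces, and it vanishes outside $\{0<\delta<(K+L)\eta\}$. The truncation is inactive where $\delta\ge K\eta$, because $-L\eta\le f\le0$. Wherever it is inactive, $\partial_{x_1}\psi=f'(\alpha)+f'(\alpha')$. For $K\ge2L$ it follows that $|\nabla_{x,t}\psi|\le C$ and:
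\begin{itemize}
\item $\partial_{x_1}\psi\ge1$ in the layer $\{K\eta<\delta<(K+L)\eta\}$;
\item at a.e.\ point of the collar, either $\partial_{x_1}\psi\ge\frac12$ or $|\nabla_{x,t}\psi|\le C/K$.
\end{itemize}
Define
$$
z'=z+\tilde Z+C_1A^2\,(0,\,0,\,\partial_{x_1}\psi,\,-\partial_t\psi\,e_1).
$$
The last term is in the kernel of $\mathcal L$. If $C_1=C_1(d)$ is large, then wherever $\partial_{x_1}\psi\ge\frac12$ we have $e'\ge C_1A^2/4$ and $\omega(z')\le CC_1^{-1/2}$, so $z'$ is hot. In the rest of the collar $|z'-z|\le\epsilon$, provided $K=C_2A^2/\epsilon$ with $C_2=C_2(d)$ large. Property (iii) is immediate from the construction.

Divide $Q$ into cells of side $\eta$. At most $CK\eta^{-d}$ of them meet $\{\delta\le(K+L)\eta\}$, and in each of these $z'$ jumps across boundedly many hyperplanes. Let the $Q_i$ be their maximal dyadic subcells that avoid the hyperplanes. Each $\eta$-cell contains $O(2^{jd})$ such subcells of side $2^{-j}\eta$. Summing over $j$ gives (ii).
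\end{proof}

\begin{proof}[Proof of Proposition \ref{P:block}]
Put $z_0=(0,0,\Gamma e,\Gamma F)$. For large $\Gamma$, each of its finitely many values is either hot or zero, and zero is exact. As above, decompose $\{e>0\}$, up to a null set, into cells on which $z_0$ is constant, with $\sum\ell_i^{d+1-s}<\infty$ for all $s<1$.

Choose $\epsilon_0\in(0,1)$ such that every state within $2\epsilon_0$ of a hot state has $e\ge1$ and $\omega\le\omega_0$. We obtain $z_{n+1}$ from $z_n$ by applying Lemma \ref{L:cell} in every cell of generation $n$, with
$$
A_n=C_0^n(\Gamma\max e)^{1/2},\qquad\epsilon_n=2^{-n}\epsilon_0,\qquad\eta_n=2^{-n^2}.
$$
By (i) the lemma remains applicable at every generation. Let $\Sigma_n(s)$ be the sum of $\ell_i^{d+1-s}$ over generation $n$. By (ii), $\Sigma_n(s)\lesssim_s2^{-c_sn^3}$ with $c_s>0$.

The difference $z_{n+1}-z_n$ is $O(A_n^3)$ and vanishes outside a set of measure $\Sigma_n(0)$. So $z_n$ converges in every $L^r$, $r<\infty$, to a field $\mathcal Z(u,q)$ that is exact almost everywhere. Since $\mathcal L\mathcal Z(u,q)=\mathcal Lz_0$, the pair $(u,q)$ is an Euler solution with the stated $D$.

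Let $g$ be the part of $v_{n+1}-v_n$ supported in a cell of side $\ell$. By (iii),
$$
\|g(\cdot+y)-g\|_{L^1}\lesssim A_n^3\min\{\ell^{d+1},\eta_n^{-1}\ell^d|y|\}\le A_n^3\eta_n^{-1}\ell^{d+1-s}|y|^s .
$$
Sum over the cells and use the uniform bound. The $r$-th power of the $L^r$ norm of the increment of $v_{n+1}-v_n$ is then $O(A_n^{3r}\eta_n^{-1}\Sigma_n(s)|y|^s)$. The $r$-th roots of these bounds are summable in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp} in case {\rm(a)}]
Here $p<\infty$ and $h<0$. Choose $a\in(h,0)$ with $a\ge-\frac d2$ and $\gamma_d(a)<\gamma$. Then choose $s$ with $p\sigma<s<1+a(p-3)$. For a large integer $\lambda$ put
$$
k=\lceil\lambda^{d+2a}\rceil,\qquad N=(\lambda^{d+2}/k)^{1/2}\simeq\lambda^{1-a},\qquad J=\lfloor N/2\rfloor-1 .
$$

\step1{One stage of the cascade}

Divide $[0,1]^d$ into cubes of side $\lambda^{-1}$ and reserve one of them, $K_0$. Select $k$ boxes $P_i=K\times[\frac{2j}N,\frac{2j+1}N]$ with $K\ne K_0$ and $1\le j\le J$, using only $\lceil k/J\rceil$ cubes and $\min\{k,J\}$ values of $j$. Let $S_i$ be the map $(x,t)\mapsto(x/\lambda,t/N)+\text{const}$ that sends $P=[0,1]^{d+1}$ onto $P_i$. Let $\nu_0$ be the uniform probability measure on $[0,1]^d\times\{0\}$, and let $\nu_{n+1}=\frac1k\sum_i(S_i)_\#\nu_n$.

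We transport $\nu_0$ to $\nu_1$ as follows. During $[0,\frac1N]$ every cube moves with constant velocity onto $K_0$. For each $P_i$, a fraction $\frac1k$ of the resulting density waits in $K_0$ until time $\frac{2j-1}N$. It then moves with constant velocity to the bottom face of $P_i$. The total density $e$ and flux $F$ are step functions. They vanish outside $P\setminus\bigcup P_i$ and satisfy $\partial_te+\div F=\nu_0-\nu_1$. Proposition \ref{P:block} gives a solution $(u_0,q_0)$, vanishing outside $P\setminus\bigcup P_i$, with dissipation $\Gamma(\nu_1-\nu_0)$.

\step2{Self-similar repetition}

Define
$$
u_{n+1}=\frac N\lambda\sum_iu_n\circ S_i^{-1},\qquad q_{n+1}=\frac{N^2}{\lambda^2}\sum_iq_n\circ S_i^{-1}.
$$
This is the scaling of the Euler equations, and the copies of $(u_0,q_0)$ of all generations live on disjoint sets. Since $N^2\lambda^{-d-2}=\frac1k$, the dissipation of $u_n$ is $\Gamma(\nu_{n+1}-\nu_n)$. By disjointness,
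$$
\|u_n\|_{L^p}^p+\|q_n\|_{L^{p/2}}^{p/2}+\sup_{y\in\R^d}\frac{\|u_n(\cdot+y)-u_n\|^p_{L^p}}{|y|^s}\lesssim\Big(\frac{k\lambda^s}{\lambda^dN}\Big(\frac N\lambda\Big)^p\Big)^n=\Big(\Big(\frac N\lambda\Big)^{p-3}\lambda^{s-1}\Big)^n .
$$
For large $\lambda$ this decays geometrically. Hence $u=\sum u_n$, extended periodically, solves \eqref{E}. Since $s>p\sigma$, it lies in $L^p_tW^{\sigma,p}\subset L^p_tB^\sigma_{p,\infty}$.

On $\T^d\times(0,1)$ we have $D=\Gamma\lim\nu_n$. The limit is a probability measure on the attractor of the maps $S_i$, which stays away from $t=0$ and $t=1$. The dimension of the attractor is at most the sum of the upper box dimensions of its projections to space and time, hence at most
$$
\frac{\log\lceil k/J\rceil}{\log\lambda}+\frac{\log\min\{k,J\}}{\log N}.
$$
As $\lambda\to\infty$ this tends to $(d-1+3a)_++\min\{1,\frac{d+2a}{1-a}\}=\gamma_d(a)<\gamma$.
\end{proof}

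\subsection{H\"older solutions}

We construct velocities that depend on $m$ space variables only. They have the form $U=(v,\theta)$, where $v$ has $m$ \emph{active} components and $\theta$ consists of \emph{passive} components. Any further components are set to zero. There are two settings:
$$
\begin{array}{c|cccccc}
&m&\text{passive components}&\beta&\eps&\varkappa&N\\\hline
\text{(I)}&3&0&<1/7&\lambda^{-3/7}&\eps&3/2\\
\text{(II)}&6&5&<1/3&\lambda^{-2/3}&1&7/2
\end{array}
$$
We take $\lambda$ to be a $21$st power, so that $\eps^{-1}$ is an integer.

The index $i$ runs over all components and $j,k,l$ run over the active ones. Repeated indices are summed. As in \cite{Is22,DK}, we relax the momentum and the energy equations together:
\begin{equation}\label{relax}
\div v=0,\qquad D_tU+\nabla q+\div S=0,\qquad D_te+S:\nabla U+\div\varphi=0 .
\end{equation}
Here $(\div S)_i=\partial_jS_{ij}$ and $S:\nabla U=S_{ij}\partial_jU_i$. The passive rows of $\nabla q$ and of $I$ are zero. System \eqref{relax} implies
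\begin{equation}\label{cons}
\partial_t\big(\tfrac12|U|^2+e\big)+\div\big((\tfrac12|U|^2+e+q)v+S^TU+\varphi\big)=0 .
\end{equation}

\begin{lemma}\label{L:algebra}
The following operations preserve \eqref{relax}.
\begin{itemize}
\item[(i)] Let $\rho$ be a function, $X$ a vector field, $\Xi$ an antisymmetric matrix, and $B_{ijk}$ antisymmetric in $j,k$. Write $(\div B)_{ij}=\partial_kB_{ijk}$ and $(B:\nabla U)_k=B_{ijk}\partial_jU_i$. Replace $(q,S,e,\varphi)$ by
$$
\big(q-\rho,\ \ S+\rho I+\div B,\ \ e+\div X,\ \ \varphi-B:\nabla U-D_tX+X\cdot\nabla v+\div\Xi\big).
$$
\item[(ii)] Let $E=E(t)$, and let $Y_{ij}$ have antisymmetric active block. Put $W=\div Y$, with active part $w$, and $T_{ij}=D_tY_{ij}-Y_{ik}\partial_kv_j+Y_{kj}\partial_kU_i$. Replace $(U,S,e,\varphi)$ by
\begin{gather*}
U'=U+W,\qquad S'=S-W\otimes w-T,\qquad e'=e+Y:\nabla U-\tfrac12|W|^2,\\
\varphi'=\varphi-\tfrac12|W|^2w-(e'+E)w-S'^TW+Y^T\div S .
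\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the identities $\div\div B=0$, $(\div B):\nabla U=\div(B:\nabla U)$ and
\begin{equation}\label{lie}
D_t\div X=\div(D_tX-X\cdot\nabla v).
\end{equation}
For (ii), antisymmetry gives $\div w=0$, and \eqref{lie} gives $\div T=D_tW+w\cdot\nabla U$. This proves the new momentum equation, which reads $-\div S'=-\div S+w\cdot\nabla U+(D_t+w\cdot\nabla)W$. Insert it into $S':\nabla U'=S':\nabla U+\div(S'^TW)-W\cdot\div S'$. The terms $(W\otimes w):\nabla U$ cancel, leaving
$$
S':\nabla U'=S:\nabla U-T:\nabla U-W\cdot\div S+D_t\tfrac12|W|^2+\div\big(S'^TW+\tfrac12|W|^2w\big).
$$
By antisymmetry $Y_{kj}\partial_kU_i\partial_jU_i=0$ and $Y_{kj}\partial_j\partial_kq=0$. Therefore
$$
T:\nabla U=D_t(Y:\nabla U)-Y:\nabla D_tU=D_t(Y:\nabla U)+Y:\nabla\div S .
$$
Thus $T:\nabla U+W\cdot\div S=D_t(Y:\nabla U)+\div(Y^T\div S)$. Since $w\cdot\nabla e'=\div((e'+E)w)$, the new energy equation follows.
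\end{proof}

\begin{proof}[Proof of Proposition \ref{P:holder}]
We first fix a small $\delta>0$ and then take $\lambda$ large. All other constants are independent of $\delta$, $\lambda$ and $n$.

\step0{The induction}

At stage $n$ put $L=\lambda^{-n}$, $\ell=\eps L$, $b=b_n$ and $E_n=N\sum_{i<n}b_i^2$. We assume that we have a smooth solution of \eqref{relax} on $\T^m\times[0,1]$ in which $S$ has symmetric active block. In the notation of \eqref{fields}, we require
\begin{equation}\label{ind}
\Big\|\frac{L\nabla U}{\varkappa b}\Big\|,\quad\Big\|\frac S{b^2}\Big\|,\quad\Big\|\frac{e+E_n}{b^2}\Big\|,\quad\Big\|\frac\varphi{b^3}\Big\|\ \le\ \delta .
\end{equation}
In setting (II) we also require $\varphi=0$. For $n=1$ we take the zero solution.

A \emph{profile} is a function $F(x,t,\xi)$ with $\xi\in\T^m$, and $\av F$ is its mean in $\xi$. Within this proof, $F=O(g)$ means that $F/g$ is $\{Z_0,Z_j,\partial_\xi\}$-bounded. For a function of $(x,t)$, $f=\cO(g)$ means that $f/g$ is $\{Z_0,\eps Z_j\}$-bounded. The weight $g$ is always a constant times a power of $b$. By \eqref{amp}, $Z_0$ preserves both classes. Thus on the class $\cO$, the operator $D_t$ costs a factor $b/L$ and $\nabla$ costs a factor $1/\ell$.

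Let $\Phi$ be a phase whose components are as in Lemma \ref{L:transport}, and let $A=L\nabla\Phi$. Then $A=O(1)$ and $|A-I|\le C\delta\varkappa$. Put
$$
[F]:=F(x,t,\Phi/\eps),\qquad\bar\partial_j:=A_{kj}\partial_{\xi_k},\qquad\cI_jF:=\bar\partial_j(\bar\partial_k\bar\partial_k)^{-1}(F-\av F).
$$
The operators $\bar\partial_j$ and $\cI_j$ commute with one another, and
\begin{equation}\label{rules}
\bar\partial_j\cI_jF=F-\av F,\qquad\ell\partial_j[F]=[\bar\partial_jF+\eps Z_jF],\qquad Z_0[F]=[Z_0F].
\end{equation}
If $F=O(1)$, then $[F]=\cO(1)$ by Lemma \ref{L:gevrey}. Also $\cI_jF=O(1)$. Indeed, the Fourier symbol of $\cI_j$ is analytic in $A$ near $I$, uniformly in the frequency, and summing the Fourier series costs only $m+1$ further derivatives in $\xi$.

A \emph{wave} is a phase together with a profile $\sW$, whose active part we denote by $\sw$. In Steps 1 and 2 we construct finitely many waves with the following properties. Boundedly many profiles are non-zero at each $(x,t)$, the functions $[\sW]$ have disjoint supports, and
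\begin{gather}
\sW=O(b),\qquad\av\sW=0,\qquad\bar\partial_j\sw_j=0,\qquad\sw_j\bar\partial_j\sW=0,\label{W1}\\
\sum\av{\sW\otimes\sw}=S+\rho I,\qquad\tfrac12\sum\av{|\sW|^2}=e+E_{n+1},\qquad\tfrac12\sum\av{|\sW|^2\sw}=\varphi .\label{W2}
\end{gather}
The sums run over the waves, and $\rho=O(b^2)$ is a function of $(x,t)$. Note that $e+E_{n+1}=Nb^2+O(\delta b^2)$.

\step1{The waves in setting {\rm(I)}}

We follow the idea of De Lellis and Kwon \cite{DK} of shifting the tubes from one Lagrangian cell to the next. Let $\chi\ge0$ be Gevrey and supported in $(-1,1)$, with $\sum_{r\in\Z}\chi^2(\cdot-r)=1$. For $r\in\Z$ let $\Phi^r$ be the phase that equals $x/L$ when $s=r$. If $s$ does not take this value, we use the nearest endpoint of $[0,1]$. For $\iota=(r,\mathbf n)$ with $\mathbf n\in(\Z/L^{-1}\Z)^3$, set
$$
\chi_\iota=\chi(s-r)\prod_{k}\chi(\Phi^r_k-\mathbf n_k).
$$
Then $\sum\chi_\iota^2=1$ and $\sum\chi_\iota^3\gtrsim1$. Each support meets at most $N_0$ others, for an absolute constant $N_0$. The function $(\Phi^r-\Phi^{r'})/\eps$ is transported, and its gradient is at most $C\delta/L$, because $\varkappa=\eps$. On the intersection of two supports it therefore stays within $C\delta$ of a constant $c_{\iota\iota'}$.

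Let $\mathcal N\subset\T^3$ be a union of disjoint closed geodesics, four in each direction $\zeta\in\Lambda$. The set $\mathcal N-\mathcal N$ is compact and null. Fix $r_0$ such that its $3r_0$-neighbourhood has measure less than $1/N_0$, and assume $C\delta\le r_0$. Apply Lemma \ref{L:mikado} to Gevrey functions that are invariant along these geodesics and supported within distance $r_0$ of them. Denote the resulting field by $w(A,v,R,\phi;\xi)$. Define $\rho=b^2+O(\delta b^2)$ by $\tr(S+\rho I)=2(e+E_{n+1})$. With the phase $\Phi^r$, take the profile
$$
\sW_\iota=b\chi_\iota\,w\Big(L\nabla\Phi^r,\ 0,\ \frac{S+\rho I}{b^2},\ \frac{2\varphi}{b^3\sum_{\iota'}\chi_{\iota'}^3};\ \xi-y_\iota\Big).
$$
Then \eqref{W1} and \eqref{W2} hold. The supports of $[\sW_\iota]$ and $[\sW_{\iota'}]$ can meet only if $c_{\iota\iota'}-y_\iota+y_{\iota'}$ lies within $3r_0$ of $\mathcal N-\mathcal N$. By the choice of $r_0$, the shifts $y_\iota$ can be selected one at a time so that this never happens.

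\step2{The wave in setting {\rm(II)}}

Here there is a single wave. The components of its phase are restarted one at a time, each at a moment when the profile does not depend on it. No summation convention is used in this step.

\emph{Tubes.} For $P=(j,\zeta)\in\{1,\dots,6\}\times\Lambda$ let $H_P\subset\T^6$ be the subtorus $\R e_j+\R\zeta$. Each subtorus $H_P+H_{P'}+\R e_k$ has dimension at most five. Choose generic points $y_P$, and let $\mathcal T_P$ be the closed $r_0$-neighbourhood of $\{y_P,-y_P\}+H_P$. For small $r_0$ and each $k$, the sets $\mathcal T_P+\R e_k$ are pairwise disjoint.

\emph{Passive profiles.} Call a function on $\T^6$ \emph{$k$-admissible} if it is odd, Gevrey, independent of $\xi_k$, and $H_P$-invariant on $\mathcal T_P$ for every $P$. At any point $\xi$, the gradients of such functions span at least three dimensions. To see this when $\xi\in\mathcal T_P+\R e_k$, use odd functions on $\T^6/(H_P+\R e_k)$ supported close to $\pm\xi$. When $\xi$ lies in none of these sets, use odd functions on $\T^6/\R e_k$ supported close to $\pm\xi$. By compactness, a finite-dimensional space $\mathcal V_k$ of $k$-admissible functions already has this spanning property at every point.

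Let $\chi_1,\dots,\chi_6$ be $1$-periodic Gevrey functions of $s$ with $\sum\chi_k^2=1$ and $\chi_k=1$ near $\frac k6+\Z$. For $\Theta^k\in(\mathcal V_k)^5$ put $\Theta(s,\xi)=\sum_k\chi_k(s)\Theta^k(\xi)$. Locally in $(s,\xi)$, three suitable columns of $\nabla_\xi\Theta$ form a surjective linear function of $(\Theta^k)_k$, with values in the $5\times3$ matrices. The matrices of rank at most one form two submanifolds of codimension at least $8$, while $(s,\xi)$ has $7$ dimensions. Hence, for almost every choice of the $\Theta^k$,
\begin{equation}\label{rank}
\operatorname{rank}\nabla_\xi\Theta\ge2\qquad\text{everywhere.}
\end{equation}
Fix such a choice, and divide $\Theta$ by a positive function of $s$ so that $\av{|\Theta|^2}=1$.

Next choose odd, $H_P$-invariant Gevrey functions $\psi_P$, supported in $\mathcal T_P$, with $\av{\psi_P^2}=1$ and $\av{\psi_P\Theta^k}=0$ for all $k$. This is possible because the orthogonality imposes finitely many linear conditions on an infinite-dimensional space. None of these choices depends on $\delta$, $\lambda$ or $n$.

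\emph{The wave.} Let $\Phi_k$ be transported by $v$, and reset to $x_k/L$ at $t=0$ and whenever $s\in\frac k6+\Z$. Let $A^{(j)}$ be the matrix $A$ with its $j$-th row replaced by $e_j^T$. For $P=(j,\zeta)$ put $\zeta_P=(A^{(j)})^{-1}\zeta$. Then $A\zeta_P\in\zeta+\R e_j$ is tangent to $H_P$.

Let $S^{\rm a}$ and $S^{\rm p}$ be the active and passive blocks of $S$. By the spanning properties of $\Lambda$, there are scalars $\alpha_P$ close to $11^{-1/2}$ and vectors $\eta_P=O(\delta)$, analytic in $(A^{(j)},S/b^2)$, such that for each $j$
$$
\sum_\zeta\alpha_P^2\,\zeta_P\otimes\zeta_P=I+\frac{S^{\rm a}}{b^2},\qquad\sum_\zeta\alpha_P\,\eta_P\otimes\zeta_P=\frac{S^{\rm p}}{b^2}.
$$
Define
$$
\sW=b\Big(\sum_P\chi_j\alpha_P\psi_P\zeta_P,\ \ c\,\Theta+\sum_P\chi_j\psi_P\eta_P\Big),\qquad c^2=\frac{2(e+E_{n+1})-\tr S^{\rm a}}{b^2}-6-\sum_P\chi_j^2|\eta_P|^2 .
$$
Since $2N=7$, we may take $c=1+O(\delta)$. On $\mathcal T_P$ the whole profile is $H_P$-invariant, and it is odd in $\xi$. This gives \eqref{W1}. The first two identities of \eqref{W2} hold with $\rho=b^2$, by orthogonality. The third holds because $\sW$ is odd and $\varphi=0$.

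Near a time at which $\Phi_k$ is reset, only $\chi_k$ is non-zero, so $\sW$ involves neither $\xi_k$ nor $\Phi_k$. This property is preserved by products and by the operators $\bar\partial_j$, $\cI_j$, $Z_j$ and $Z_0$. All the functions of $(x,t)$ defined below are therefore smooth across the resets, and it suffices to estimate them between resets.

\step3{The correction}

For each wave put $F=\sW\otimes\sw$, $J=\frac12|\sW|^2\sw$ and $C_{ijk}=\cI_kF_{ij}-\cI_jF_{ik}$. By \eqref{W1}, $\bar\partial_jF_{ij}=0$ and $\bar\partial_jJ_j=0$. In particular $\bar\partial_kC_{ijk}=F_{ij}-\av{F_{ij}}$ and $\bar\partial_lC_{ljk}=0$. In the following definitions, every bracket is summed over the waves. For passive $i$ set
$$
Y_{ij}=\ell[\cI_j\sW_i],\qquad B_{ijk}=\ell[C_{ijk}].
$$
For active $i$ set
\begin{gather*}
P_{ijk}=\ell^2[\cI_k(\cI_j\sw_i-\cI_i\sw_j)],\qquad Y_{ij}=\partial_kP_{ijk},\qquad H_{ijk}=D_tP_{ijk}-P_{ijl}\partial_lv_k,\\
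B_{ijk}=\ell^2\partial_l[\cI_lC_{ijk}-\cI_iC_{ljk}]+H_{ijk}-H_{ikj}-H_{jki}.
\end{gather*}
Finally, set $X_j=\frac\ell2[\cI_j|\sW|^2]$ and $\Xi_{jk}=\ell[\cI_kJ_j-\cI_jJ_k]$. Apply Lemma \ref{L:algebra}(i), and then Lemma \ref{L:algebra}(ii) with $E=E_{n+1}$. The new stress is
$$
S'=S+\rho I+\div B-W\otimes w-T .
$$

Its active block is symmetric, for three reasons. The expression $\cI_lC_{ijk}-\cI_iC_{ljk}$ is invariant under the exchange $(i,l)\leftrightarrow(j,k)$. The terms $-Y_{ik}\partial_kv_j+Y_{kj}\partial_kv_i$ of $T$ have a symmetric sum. Lastly, $D_tY_{ij}=\partial_kH_{ijk}$ by \eqref{lie}, so the remaining terms add up to $-\partial_k(H_{ikj}+H_{jki})$.

We have $Y=\cO(\ell b)$, $H=\cO(\eps\ell b^2)$ and $B,X=\cO(\ell b^2)$. By \eqref{rules},
\begin{align*}
W&=[\sW]+\cO(\eps b),&\div B&=[F-\av F]+\cO(\eps b^2),\\
\div X&=\tfrac12\big[|\sW|^2-\av{|\sW|^2}\big]+\cO(\eps b^2),&\div\Xi&=[J-\av J]+\cO(\eps b^3).
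\end{align*}
By \eqref{ind}, $T$ and $Y:\nabla U$ are $\cO(\eps b^2)$. Likewise $B:\nabla U$, $D_tX$, $X\cdot\nabla v$ and $Y^T\div(S+\rho I)$ are $\cO(\eps b^3)$. Since the waves have disjoint supports, the leading parts of $W\otimes w$, $|W|^2$ and $\frac12|W|^2w$ are $[F]$, $[|\sW|^2]$ and $[J]$. All leading terms now cancel by \eqref{W2}, and
\begin{equation}\label{new}
W=\cO(b),\qquad S'=\cO(\eps b^2),\qquad e'+E_{n+1}=\cO(\eps b^2),\qquad\varphi'=\cO(\eps b^3).
\end{equation}

\step4{Removal of the energy current in setting {\rm(II)}}

The new passive components satisfy $\frac\ell b\nabla\theta'=[\nabla_\xi\Theta]A+\cO(\delta+\eps)$. Let $g=\sum_i\nabla\theta'_i\otimes\nabla\theta'_i$. By \eqref{rank}, two eigenvalues of $g$ are $\gtrsim b^2/\ell^2$. Hence $(\tr g)I-g$ is invertible, with inverse $\cO(\ell^2/b^2)$. Put
$$
V=\big((\tr g)I-g\big)^{-1}\varphi',\qquad B'_{ijk}=\partial_j\theta'_i\,V_k-\partial_k\theta'_i\,V_j\quad\text{for passive }i,
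$$
and $B'_{ijk}=0$ for active $i$. Then $B':\nabla U'=\varphi'$ and $B'=\cO(\eps\ell b^2)$. Apply Lemma \ref{L:algebra}(i) with $B'$ to the new solution. This makes $\varphi'=0$, leaves the active block of $S'$ unchanged, and preserves \eqref{new}.

\step5{Conclusion}

The vector fields of stage $n+1$ are
$$
Z_j'=\frac1{\lambda\eps}\,\eps Z_j,\qquad Z_0'=\frac b{\lambda\eps b_{n+1}}\Big(\eps Z_0+\frac{w_j}b\,\eps Z_j\Big).
$$
By \eqref{amp}, $b/b_{n+1}=\cO(\lambda^\beta)$. So the new fields are $\lambda^{\beta-1}\eps^{-1}$ times combinations of $Z_0$ and $\eps Z_j$ with $\cO(1)$ coefficients. This factor tends to zero as $\lambda\to\infty$. By Lemma \ref{L:gevrey}(i), each $\cO(1)$ quantity above therefore has norm at most $C$ at stage $n+1$. The four quantities in \eqref{ind} are then bounded by $C$ times
$$
\lambda^{\beta-1}\eps^{-1}\varkappa^{-1},\qquad\eps\lambda^{2\beta},\qquad\eps\lambda^{2\beta},\qquad\eps\lambda^{3\beta}.
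$$
The last one is needed only in setting (I). In both settings the required expressions are negative powers of $\lambda$, so the induction closes.

The increments of $U$ and $q$ at stage $n$ are bounded by $Cb_n$ and $Cb_n^2$. Hence $U$ and $q$ converge uniformly. Also $S\to0$, $\varphi\to0$ and $e\to-N\sum b_n^2$ uniformly. Passing to the limit in the momentum equation and in \eqref{cons} gives an Euler solution with the stated $D$. The bounds on $W_n$ follow from \eqref{new}, since $\ell\ge\lambda^{-n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp} in cases {\rm(b)} and {\rm(c)}]
By case (a) we may assume $\sigma\ge\frac1p$, so that $0\le h\le\sigma$. Choose $\sigma<\beta'<\beta$, with $\beta$ allowed in Proposition \ref{P:holder}. Then choose $a\in(h,\beta')$ with $\gamma_d(a)<\gamma$. Put
$$
\alpha=\frac{2a}{1-a},\qquad\nu=\frac{2\beta'}{1-a},\qquad\text{so that}\quad0<\alpha<\nu<1 .
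$$
Let $K\subset(0,1)$ be a self-similar Cantor set of dimension $\alpha$, with its natural probability measure $\mu$. For $r\le2$, intervals of radius $r$ centred on $K$ have measure $\simeq r^\alpha$, and the $r$-neighbourhood of $K$ has length $\lesssim r^{1-\alpha}$. We shall obtain $D=N\,dx\otimes\mu$, whose support has dimension $d+\alpha=\gamma_d(a)$.

\step1{The amplitudes}

Let $\tau_n=\lambda^{-(1-a)(n-1)}$ and $r_n(t)=\tau_n+\dist(t,K)$. Put $c_1=1$ and $g_1=0$, and for $n\ge2$ put
$$
c_n(t)=\int\Big(1+\frac{(t-t')^2}{\tau_n^2}\Big)^{-\nu/2}d\mu(t'),\qquad g_n(t)=\frac1\pi\int\arctan\frac{t-t'}{\tau_n}\,d\mu(t').
$$
A dyadic decomposition gives $c_n\simeq\tau_n^\nu r_n^{\alpha-\nu}$ on $[0,1]$, with constants independent of $n$ and $\lambda$. Hence $\lambda^{-2\beta'}\lesssim c_{n+1}/c_n\lesssim\lambda^{-2a}$. Since $\nu<1$, we also have $|g_{n+1}-g_n|\lesssim c_n$. For large $\lambda$, and then large $\Gamma$, define
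$$
b_n^2:=\Gamma^2(c_n-c_{n+1})+g_n-g_{n+1}\simeq\Gamma^2c_n .
$$
The first condition in \eqref{amp} holds, $\sum\sup b_n<\infty$, and
$$
\sum_nb_n^2(t)=\Gamma^2+\tfrac12-\mu([0,t]).
$$

The explicit kernels show that $b_n^2$ extends holomorphically to the disc of radius $r_{n+1}(t)/8$ about $t$, where it is $O(b_n^2(t))$. On a disc of radius $R=c\,r_{n+2}(t)$, the functions $\log b_n$ and $\log b_{n+1}$ therefore stay within $\frac12$ of their values at $t$. Cauchy's estimate on $k$ nested discs bounds the derivatives in \eqref{amp} by $(2k/(\lambda^nb_n(t)R))^k$. Moreover
$$
\lambda^nb_nR\gtrsim_\lambda\Gamma\lambda^n\tau_n^{\nu/2}r_n^{1-(\nu-\alpha)/2}\ge\Gamma\lambda^n\tau_n^{1+\alpha/2}\ge\Gamma .
$$
As $k^k\le k!^2$, the second condition in \eqref{amp} holds for large $\Gamma$. Proposition \ref{P:holder} now gives a solution with $D=N\,dx\otimes\mu$.

\step2{Regularity}

Constants may now depend on $\lambda$ and $\Gamma$. We have $\|u(t)\|_{C^\sigma}\lesssim\sum_n\lambda^{n\sigma}b_n(t)$. If $p=\infty$, this is bounded because $b_n\lesssim\lambda^{-an}$ and $a>h=\sigma$. If $p<\infty$, we sum over the $O(n)$ dyadic values $r\in[\tau_n,2]$ of $r_n$:
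$$
\int_0^1b_n^p\,dt\lesssim\sum_r\tau_n^{\nu p/2}r^{1-\alpha-(\nu-\alpha)p/2}\lesssim n\big(\lambda^{-np\beta'}+\lambda^{-n(1+a(p-3))}\big).
$$
Both $p\beta'$ and $1+a(p-3)$ exceed $p\sigma$. Hence $u\in L^p_tC^\sigma_x\subset L^p_tB^\sigma_{p,\infty}$.
\end{proof}

\section{Corollaries}\label{S:cor}

\subsection{The Euler equations}
Taking $p=\infty$ in Theorem \ref{T:sharp}(c) gives the following.

\begin{corollary}[Local energy inequality up to the Onsager exponent]\label{C:onsager}
For $d\ge11$ and every $\sigma<\frac13$ there is a weak solution $u\in L^\infty_tC^\sigma_x$ of \eqref{E} with $D\ge0$ and $D\ne0$.
\end{corollary}

\subsection{The Navier--Stokes equations}

\begin{corollary}[Vanishing viscosity]
Let $u^\nu$ be smooth Navier--Stokes solutions with viscosity $\nu\to0$, bounded in $L^p_tB^{\zeta_p/p}_{p,\infty}$, where $3<p<\infty$ and $0<\zeta_p<p$. Suppose that $\nu|\nabla u^\nu|^2$ converges in $\mathcal D'_{x,t}$ to a measure that charges a Borel set of dimension $d+1-\kappa$, with $\kappa>0$. Then \eqref{zeta} holds.
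\end{corollary}

\begin{proof}
By the Aubin--Lions lemma, a subsequence converges in $L^3_{x,t}$ to an Euler solution with the same Besov regularity. The pressures converge in $L^{3/2}_{x,t}$. The local energy balance then gives $\nu|\nabla u^\nu|^2\to D$, and Corollary \ref{C:int} applies.
\end{proof}

\section{Discussion}\label{S:disc}

\subsection{Intermittency in turbulence}
For $1\le\kappa\le d$, inequality \eqref{zeta} reads $\zeta_p\le\frac p3-\kappa\frac{p-3}3$. The right-hand side is the law of the $\beta$-model \cite{FSN}. De Rosa and Isett \cite{DI} proved this bound under a Lagrangian Minkowski-type assumption on $\spt D$. In the range $1\le\kappa\le d$, Corollary \ref{C:int} obtains it from the space-time Hausdorff dimension alone.

For $\kappa<1$ that is impossible in general. The examples of Theorem \ref{T:sharp} with $h>0$ have dimension close to $d+\frac{2h}{1-h}$, which is smaller than the $\beta$-model value $d+3h$. This happens already for $d=3$.

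\subsection{Comparison with experimental data}
The simulations quoted in \cite[Section 5.2]{DDII} give $\frac{d\zeta_p}{dp}\approx0.303$ at $p=3$. If one accepts this value together with $\zeta_3=1$, then \eqref{zeta} requires a space-time dimension of at least about $3.87$. The spatial dimension measured by Meneveau and Sreenivasan, also quoted there, is about $2.87$. This comparison is only heuristic.

\subsection{Sharpness of the results and convex integration}\label{S:open}
The exponent $\frac{2\sigma}{1-\sigma}$ appears in \cite{DH} as a lower bound for the dimension of singular times. The solutions of \cite{DT} can have a Cantor-type total energy, but their $D$ is only known to be a distribution. Theorem \ref{T:sharp} needs control of the local energy balance. In three dimensions, such control was achieved in $C^{1/15-}$ by Isett \cite{Is22}, in $C^{1/7-}$ by De Lellis and Kwon \cite{DK}, and in $B^{1/3-}_{3,\infty}\cap L^{\infty-}$ by Giri, Kwon and Novack \cite{GKN}, the last building on \cite{NV}.

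Proposition \ref{P:block} uses a linear relaxation in the spirit of \cite{DLS} and the Mikado flows of \cite{DS}. Its spatial regularity is comparable to that of \cite{GKN}, although the bounds there are uniform in time and ours are not. Obtaining fractional regularity from $L^1$ and $BV$ bounds on a piecewise constant iteration is a method from elasticity \cite{RZZ}. The self-similar assembly resembles Scheffer's construction \cite{Sch}.

In Proposition \ref{P:holder}, the transported phases come from \cite{Is17}. The exponent $\frac17$ and the cell-by-cell shifts of setting (I) are those of \cite{DK}; what we add there is the singular dissipation. Treating passive scalars as velocity components is classical, and is used for anomalous dissipation in \cite{BD}. Setting (II) has two further ingredients. Resetting one phase at a time replaces the gluing of \cite{Is18}. The passive components absorb the energy current, which is the error behind the heuristic barrier at $\frac14$ described in \cite{GKN}.

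Both ingredients use the extra dimensions. Sharpness for $d=3$, $p=\infty$ and all $\sigma<\frac13$ would include the three-dimensional version of Corollary \ref{C:onsager}. That is the strong Onsager conjecture of \cite{Is22}, which to our knowledge is open. We also leave open whether $|D|\ll\mathcal H^\gamma$ at the endpoint $\gamma=\gamma_d(h)$.

\end{document}
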